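# Exact centralizers of minimal Cantor actions

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every countably infinite group $G$, we determine which countable groups, and more generally which locally compact groups, are the full centralizer of a free minimal action of $G$ on the Cantor set. A countable group $H$ occurs if and only if the centre of $G$ embeds in the centre of $H$. We also realize normalizers exactly and transfer centralizers between acting groups. Two obstructions show that subshifts behave differently.

## 1. Introduction

For a Cantor set $X$, the group $\mathrm{Homeo}(X)$ is Polish. The stabilizers of clopen sets form a subbasis at the identity. If $G$ acts on $X$, we write $\mathrm{Aut}(X,G)$ for its centralizer in $\mathrm{Homeo}(X)$. The centre of $G$ is $Z(G)$.

### Previous results

Cortez and Petite [CP] proved three embedding theorems.

- Every countable residually finite group embeds in the centralizer of a minimal Cantor homeomorphism.
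- The centralizer of any free minimal Cantor action embeds in such a centralizer.
- Every countable group embeds in the normalizer of a free minimal action of some free abelian group.

Glasner, Tsankov, Weiss and Zucker [GTWZ] treated subgroups of compact groups, for every countably infinite acting group $G$. Zucker [Z] proved that every countable group embeds in $\mathrm{Aut}(X,G)$ for some free minimal Cantor $G$-action. Frisch, Seward and Zucker [FSZ] constructed free actions on which countably many prescribed infinite normal subgroups act minimally. Bernshteyn and Frisch [BF] removed the normality assumption.

These theorems give no upper bound on the centralizer. The exact realizations I know of concern special families. Examples are infinite finitely generated abelian groups with cyclic torsion [DDMP], certain abelian groups of exponent two modulo the shift [DGKKK], and the centralizers $Z(G)$ and $G$ for certain residually finite $G$ [GP].

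### New results

An equicontinuous minimal Cantor action is a translation action on a quotient $P/L$ of a profinite group, and its centralizer is the compact group $N_P(L)/L$. The main theorem classifies the locally compact centralizers in all other cases.

**Theorem A.** *Let $G$ be a countably infinite group, $H$ a locally compact group, and $\iota:Z(G)\to H$ a homomorphism. The following are equivalent.*

1. *There are a free, minimal, non-equicontinuous action of $G$ on a Cantor set $X$ and a topological isomorphism $H\to\mathrm{Aut}(X,G)$ sending $\iota(z)$ to $z$ for all $z\in Z(G)$.*
2. *$H$ is totally disconnected and second countable, $\iota$ is injective with central image, and either $[G:Z(G)]=\infty$ or $\iota(Z(G))$ is not relatively compact.*

In particular:

- **A countable group $H$ is the full centralizer of a free minimal Cantor $G$-action if and only if $Z(G)$ embeds in $Z(H)$.**
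- The locally compact centralizers of minimal Cantor homeomorphisms are exactly the infinite procyclic groups and the totally disconnected, second countable, locally compact groups with a discrete central copy of $\mathbb Z$.
- If $Z(G)$ is trivial, every totally disconnected, second countable, locally compact group occurs.

The next two results are exact versions of the other two theorems of [CP]. The first does not require local compactness.

**Theorem B.** *Let a countable group $\Delta$ act minimally on a Cantor set $Y$, and let $H$ be any closed subgroup of $\mathrm{Aut}(Y,\Delta)$.*

1. *Every countably infinite group $G$ has a free minimal Cantor action with $\mathrm{Aut}(X,G)\cong Z(G)\times H$ as topological groups.*
2. *If $\Delta=\langle T\rangle$ is not equicontinuous and $T\in H$, then $H$ lifts to a minimal almost one-to-one Cantor extension of $(Y,T)$ whose centralizer is exactly $H$.*

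**Theorem C.**

1. *Let $\Lambda$ be a countable group that is not locally finite. It has a free action on a Cantor set $X$ with the following property. Every subgroup $G\le\Lambda$ that is not locally finite acts minimally, and every homeomorphism $\varphi$ with $\varphi G\varphi^{-1}\subseteq\Lambda$ belongs to $\Lambda$. Thus the centralizer and normalizer of each such $G$ in $\mathrm{Homeo}(X)$ are $C_\Lambda(G)$ and $N_\Lambda(G)$.*
2. *Every countable group is the outer automorphism group of the topological full group $[[T]]$ of a minimal Cantor homeomorphism $T$.*

Bruce and Takeishi [BT] recently proved the analogue of C(2) for purely infinite groupoids. Their full groups are finitely generated, simple and nonamenable. Those in C(2) are amenable by [JM].

Finally, two features of minimal Cantor systems cannot be obtained with subshifts over finite alphabets.

**Theorem D.**

1. *Some four-generated, solvable, residually finite group embeds in the automorphism group of no $\mathbb Z$-subshift.*
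2. *Every nonempty $\mathbb Z$-subshift has a measure of maximal entropy that is invariant under all its automorphisms.*

By D(1), even the residually finite theorem of [CP] fails for subshifts. Minimal Cantor systems need not have any measure invariant under their centralizer [FSZ]. Frisch and Tamuz [FT] asked whether subshifts always do, and proved this in zero entropy; see [CCKP] for later partial results. Part D(2) answers their question.

### Method

We start with a flow carrying the desired symmetries and blow up one orbit of closed sets. This is a semicocycle extension in the sense of [FK]. Over odometers, such extensions are used in [GP] to control automorphisms, which automatically descend to the maximal equicontinuous factor.

Our base is not a canonical factor. The key step is to show that automorphisms nevertheless descend when the extension is chosen generically.

## 2. Syndetic independence

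A group $Q$ acts on $\{0,1\}^Q$ by $(g\sigma)(f)=\sigma(fg)$. A set $R\subseteq Q$ is *syndetic* if there is a finite $K$ such that $Kg\cap R\ne\emptyset$ for all $g$.

For the integers, the next lemma is due to Huang, Li and Ye [HLY]. Our use of the Lovász local lemma follows [ABT].

**Lemma 1.** *Let $Q$ be countably infinite, $R\subseteq Q$ syndetic, and $\Sigma\subseteq\{0,1\}^Q$ a subshift. If every function $R\to\{0,1\}$ extends to a point of $\Sigma$, then $\Sigma$ is not minimal.*

*Proof.* Let $K$ witness syndeticity, and let $F$ be a union of $n$ disjoint right translates of $K$. Every $Fg$ contains at least $n$ points of $R$.

Fix $\sigma\in\Sigma$ and choose $\rho\in\{0,1\}^R$ by independent fair coin tosses. Let $B_g$ be the event that $\rho(fg)=\sigma(f)$ for every $f\in F$ with $fg\in R$. It has probability at most $2^{-n}$. It shares variables with at most $n^2|K|^2$ of these events, counting itself.

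Choose $n$ with $e\,2^{-n}n^2|K|^2\le1$. The local lemma and compactness give a $\rho$ avoiding every $B_g$. Extend it to $\tau\in\Sigma$. No translate of $\tau$ agrees with $\sigma$ on $F$, so the orbit of $\tau$ is not dense. ∎

## 3. Removing unwanted symmetries

A *frame* consists of a Polish group $\Lambda$, a countable normal subgroup $\Gamma$, and open subgroups $V_1\ge V_2\ge\cdots$ forming a neighbourhood basis of $1$, such that:

- $V_1$ centralizes $\Gamma$;
- each $\Gamma_j:=\Gamma\cap V_j$ is central in $\Lambda$ and has finite index in $\Gamma_1$.

Call $G\le\Gamma$ *large* if $[G:G\cap\Gamma_1]=\infty$. The simplest example is the *discrete frame*, where $\Lambda=\Gamma$ and $V_j=\{1\}$. There, large means infinite.

A *$\Lambda$-flow* is a continuous action on a nonempty compact metrizable zero-dimensional space $W$. Every clopen subset of $W$ is $V_j$-invariant for large $j$.

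Let $\pi_j:W\to W_j$ identify the points that no $V_j$-invariant clopen set separates. The space $W_j$ is compact, metrizable and zero-dimensional. Since $\Gamma$ commutes with $V_j$, it acts on $W_j$, and $\pi_j$ is $\Gamma$-equivariant. Call $W$ *separated* if, for all $j,\lambda,w$,

$$\pi_j(\lambda w)=\pi_j(w)\ \Longrightarrow\ \lambda\in V_j.$$

Separated flows are free. In the discrete frame the two notions coincide.

Let $\mathcal A$ be a nonempty countable family of homomorphisms $\alpha:G_\alpha\to\Gamma$ with large domains $G_\alpha\le\Gamma$. Assume that $\lambda^{-1}\alpha(\cdot)\lambda\in\mathcal A$ whenever $\alpha\in\mathcal A$ and $\lambda\in\Lambda$. Define the subgroups

$$G_{\alpha,j}=\{g\in G_\alpha:\alpha(g)\in g\Gamma_j\}.$$

**Theorem 2.** *Let $W$ be a separated $\Lambda$-flow. Suppose that every $G_\alpha$ acts minimally, as does every $G_{\alpha,j}$ that has finite index in $G_\alpha$. Then there is an almost one-to-one extension of $\Lambda$-flows $\pi:X\to W$, with $X$ a Cantor set, such that:*

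*(a) $\Lambda$ embeds topologically as a closed subgroup of $\mathrm{Homeo}(X)$, and every subgroup that is minimal on $W$ is minimal on $X$;*

*(b) if $\alpha\in\mathcal A$ and $\varphi\in\mathrm{Homeo}(X)$ satisfy $\varphi g=\alpha(g)\varphi$ for all $g\in G_\alpha$, then $\varphi\in\Lambda$.*

The proof has five steps.

### Step 1. Approximations

Fix $o\in W$, and put $o_j=\pi_j(o)$ and $C_j=\pi_j^{-1}(o_j)$. The sets $C_j$ are closed, decreasing and $V_j$-invariant. By separation, distinct cosets $\lambda V_j$ give disjoint sets $\lambda C_j$.

The translates of $C_1$ under $G_\alpha$ therefore form an infinite disjoint family. If $C_1$ had interior, finitely many of them would cover $W$ by minimality. So $C_1$ is nowhere dense. It follows that each $W_j$ is infinite. Since $\Lambda/V_1$ is countable, $W^\circ=W\setminus\Lambda C_1$ is comeagre.

Let $\Omega=\{(j,V_j\lambda):j\ge1,\ \lambda\in\Lambda\}$, a countable set. We abbreviate its elements to $(j,\lambda)$. Make $P=W\times\{0,1\}^\Omega$ a $\Lambda$-flow by

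$$\mu(w,y)=(\mu w,\mu y),\qquad(\mu y)(j,\lambda)=y(j,\lambda\mu).$$

Let $\pi:P\to W$ be the projection.

A *condition* is a sequence $p=(\eta_j)$, where $\eta_j$ is a continuous $\{0,1\}$-valued function on a clopen subset of $W_j$ that misses $o_j$. All but finitely many domains must be empty. Conditions are ordered by extension. Put

$$Y_p=\{(w,y):y(j,\lambda)=\eta_j(\pi_j(\lambda w))\text{ whenever the right side is defined}\}.$$

This is a subflow projecting onto $W$. Each fibre is a product, in which each coordinate is either prescribed or free. For finite $E\subseteq\Omega$, the set of $E$-patterns allowed over $w$ is locally constant in $w$. In particular, the points over $W^\circ$ are dense in $Y_p$.

If $w\in W^\circ$, then for each $j$ the points $\pi_j(\lambda w)$, indexed by the cosets $V_j\lambda$, are distinct and differ from $o_j$. Take an $E$-pattern allowed over $w$. By extending the $\eta_j$ to small disjoint clopen neighbourhoods of finitely many of these points, we can prescribe that pattern over a neighbourhood of $w$. This proves:

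$(*)$ *If an open set $U\subseteq P$ meets $Y_p$, then there are an extension $q$ of $p$ and a nonempty open $O\subseteq W$ with $Y_q\cap\pi^{-1}(O)\subseteq U$.*

### Step 2. Minimal factors ignore the free coordinates

For a continuous $f:P\to\{0,1\}$ and $G=G_\alpha$, write $f^G(x)=(f(gx))_{g\in G}$.

**Claim.** *If $f^G(Y_p)$ is contained in a minimal subshift, then $f$ is constant on each fibre of $Y_p\to W$.*

Suppose $f$ is not constant on some fibre. It depends on $y$ only through a finite set $E\subseteq\Omega$. By local constancy, there are a nonempty clopen $O\subseteq W$ and patterns $a_0,a_1\in\{0,1\}^E$, both allowed over every point of $O$, such that

$$w\in O,\ y|_E=a_i\ \Longrightarrow\ f(w,y)=i.$$

Choose $m$ such that $f$ and $O$ are $V_m$-invariant and $E$ involves only indices $j\le m$. The central group $\Gamma_m$ fixes every coordinate with $j\le m$. We may therefore work in the infinite group $Q=G/(G\cap\Gamma_m)$, and regard $f^G(Y_p)$ as a minimal subshift of $\{0,1\}^Q$.

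Fix $w\in W$. By minimality, $R_0=\{g\in Q:gw\in O\}$ is syndetic. The set $D=\{g\in Q:Eg\cap E\ne\emptyset\}$ is finite. Indeed, an equation $V_j\lambda g=V_j\lambda'$ determines $g$ modulo $\Gamma_j$, and $[\Gamma_j:\Gamma_m]<\infty$.

Choose $R\subseteq R_0$ maximal such that the sets $Eg$, $g\in R$, are disjoint. Then $Dg$ meets $R$ for every $g\in R_0$, so $R$ is syndetic.

Let $\rho\in\{0,1\}^R$. The fibre over $w$ is a product, so it contains a point $(w,y)$ with $(gy)|_E=a_{\rho(g)}$ for all $g\in R$. Then $f^G(w,y)$ extends $\rho$. This contradicts Lemma 1 and proves the claim.

### Step 3. The requirements

Consider the following requirements on a condition $p$. Throughout, $f$ ranges over continuous functions $P\to\{0,1\}$.

**(R1)** Given a clopen $B\subseteq W_j$ missing $o_j$: $B\subseteq\operatorname{dom}\eta_j$.

**(R2)** Given a clopen $U\subseteq P$: either $U\cap Y_p=\emptyset$, or $U\supseteq Y_p\cap\pi^{-1}(O)$ for some nonempty open $O$.

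**(R3)** Given $\alpha$, $f$ and a continuous $u:W\to\{0,1\}$ such that the subshift

$$\Sigma_{\alpha,u}=\{(u(\alpha(g)w))_{g\in G_\alpha}:w\in W\}$$

is minimal: either $f$ is constant on every fibre of $Y_p$, or $f^{G_\alpha}$ maps some entire fibre outside $\Sigma_{\alpha,u}$.

**(R4)** Given $\alpha,j,f$ and a continuous surjection $\theta:W\to W_j$ satisfying

$$\theta(o)=o_j,\qquad\theta(gw)=\alpha(g)\theta(w)\quad(g\in G_\alpha),$$

and agreeing with $\pi_j$ on no neighbourhood of $o$: there is $w$ with $\theta(w)\in\operatorname{dom}\eta_j$ such that $f\ne\eta_j(\theta(w))$ throughout the fibre of $Y_p$ over $w$.

By minimality, there is at most one $\theta$ for each $(\alpha,j)$. So there are countably many requirements. Once met, a requirement stays met under extension.

We check that any condition can be extended to meet any given requirement. For (R1) this is clear, and for (R2) it is $(*)$. For (R3), use Step 2 if $f^{G_\alpha}(Y_p)\subseteq\Sigma_{\alpha,u}$. Otherwise apply $(*)$ to the preimage of the complement of $\Sigma_{\alpha,u}$.

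For (R4), let $f$ depend on $y$ only through the finite set $E$. The set $\theta^{-1}(o_j)$ is nowhere dense, since otherwise finitely many of its $G_\alpha$-translates would cover $W$ and $W_j$ would be finite. For every $w$ near $o$,

$$\theta(w)\notin\operatorname{dom}\eta_j,\qquad\theta(w)\ne\pi_j(\lambda w)\quad\text{for }(j,\lambda)\in E,\ \lambda\notin V_j,$$

because these are open conditions that hold at $o$. The open set $\{\theta\ne\pi_j\}$ meets every neighbourhood of $o$. So we can choose such a $w$ in $W^\circ$ with, in addition, $\theta(w)\ne\pi_j(w)$ and $\theta(w)\ne o_j$.

Pick $(w,y)\in Y_p$. The point $\theta(w)$ differs from all the points used to prescribe $y|_E$ over $w$. We can therefore extend $p$ so as to prescribe $y|_E$ over $w$ and also set $\eta_j(\theta(w))=1-f(w,y)$. This meets (R4).

### Step 4. The extension and the proof of (a)

Choose an increasing sequence of conditions $p_n$ meeting all requirements, and put $X=\bigcap_nY_{p_n}$. From now on $\pi$ denotes its restriction to $X$. By (R1), the functions $\eta_j$ combine to give $\xi_j:W_j\setminus\{o_j\}\to\{0,1\}$, and

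$$X=\{(w,y):y(j,\lambda)=\xi_j(\pi_j(\lambda w))\text{ whenever }\lambda w\notin C_j\}.\tag{1}$$

Over $w$ there is exactly one free coordinate for each $j$ with $w\in\Lambda C_j$, and there are no others. Hence fibres over $W^\circ$ are singletons, and

$$\pi^{-1}(w)\text{ is infinite}\iff w\in\bigcap_j\Lambda C_j.\tag{2}$$

By (R2), every nonempty open subset of $X$ contains the preimage of a nonempty open subset of $W$. So minimality lifts from $W$ to $X$, and $\pi^{-1}(W^\circ)$ is dense. Being infinite and minimal, $X$ is a Cantor set.

The coordinate $y(j,1)$ is nonconstant precisely on the fibres over $C_j$. Thus the stabilizer in $\Lambda$ of the clopen set $\{y(j,1)=1\}\subseteq X$ is exactly $V_j$. The continuous homomorphism $\Lambda\to\mathrm{Homeo}(X)$ is therefore a topological embedding. Its image is Polish, hence closed.

### Step 5. Proof of (b)

Let $\varphi$ and $\alpha$ be as in (b). The group $\alpha(G_\alpha)=\varphi G_\alpha\varphi^{-1}$ is minimal on $X$, and hence on $W$. So every $\Sigma_{\alpha,u}$ is minimal.

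Given $u$, extend $u\pi\varphi$ to a continuous $f:P\to\{0,1\}$. Then $f^{G_\alpha}(X)\subseteq\Sigma_{\alpha,u}$, so by (R3) $f$ is constant on the fibres of $X$. Since $u$ is arbitrary,

$$\pi\varphi=\psi\pi$$

for a continuous surjection $\psi:W\to W$. It satisfies $\psi g=\alpha(g)\psi$.

The map $\varphi$ injects the infinite fibre over $o$ into the fibre over $\psi(o)$. By (2), for each $j$ there is $\lambda_j$ with $\psi(o)\in\lambda_jC_j$. Fix $j$ and put

$$\theta=\pi_j\lambda_j^{-1}\psi,\qquad\beta=\lambda_j^{-1}\alpha(\cdot)\lambda_j\in\mathcal A.$$

Then $\theta$ is a continuous surjection with $\theta(o)=o_j$ and $\theta(gw)=\beta(g)\theta(w)$.

Let $f$ extend the function sending $x\in X$ to the $(j,1)$-coordinate of $\lambda_j^{-1}\varphi x$. By (1), $f(x)=\xi_j(\theta(\pi x))$ whenever $\theta(\pi x)\ne o_j$. In view of (R4), $\theta$ must agree with $\pi_j$ on a neighbourhood $O$ of $o$.

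If $g\in G_\alpha$ and $go\in O$, then

$$\pi_j(\beta(g)o)=\theta(go)=\pi_j(go).$$

Separation gives $g\in G_{\beta,j}$. So $G_{\beta,j}$ contains a syndetic subset of $G_\alpha$. It therefore has finite index and acts minimally. The maps $\theta$ and $\pi_j$ agree on the dense orbit $G_{\beta,j}\,o$. Consequently

$$\pi_j\lambda_j^{-1}\psi=\pi_j\qquad\text{for all }j.\tag{3}$$

Put $\varphi_k=\lambda_k^{-1}\varphi$. By (3), the preimage in $X$ of any given clopen subset of $W$ is $\varphi_k$-invariant for large $k$.

Now fix a coordinate $(j,\mu)$. For large $k$ we have $V_k\subseteq\mu^{-1}V_j\mu$, so $w\mapsto\pi_j(\mu w)$ factors through $\pi_k$. By (1) and (3), $\varphi_k$ preserves this coordinate on the dense set $\pi^{-1}(W^\circ)$, and hence everywhere.

These two kinds of clopen sets generate the clopen algebra of $X$. Thus $\varphi_k\to\mathrm{id}$, that is, $\lambda_k\to\varphi$. Since $\Lambda$ is closed, $\varphi\in\Lambda$. ∎

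## 4. Proof of Theorem A

To construct the base flow, we adapt to locally compact groups the argument with strongly irreducible subshifts and "UFOs" from [FSZ].

**Proposition 3.** *Consider a frame with $V_1$ compact. Let $\mathcal N$ be a countable family of large subgroups of $\Gamma$, each normal in $\Lambda$. Then there is a separated $\Lambda$-flow on which every $N\in\mathcal N$ acts minimally.*

*Proof.* In this proof, a *subshift* is a subflow of $A^{V_j\backslash\Lambda}$ for some $j$ and some finite $A$. We regard its points as functions on $\Lambda$, with $(\mu x)(\lambda)=x(\lambda\mu)$.

For a compact symmetric set $D\ni1$, say that $T_0,T_1\subseteq\Lambda$ are *$D$-apart* if $DT_0\cap T_1=\emptyset$. A subshift $X$ is *strongly irreducible* if, for some such $D$, any two points $x_0,x_1\in X$ can be glued along any $D$-apart sets: some $x\in X$ agrees with $x_i$ on $T_i$. By induction and compactness, one can then glue along any family of pairwise $D$-apart sets. Finite products preserve strong irreducibility.

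For $a\notin V_j$, join $V_j\lambda$ to $V_j\mu$ when $\lambda\mu^{-1}\in V_j\{a,a^{-1}\}V_j$. This graph is invariant, has no loops, and has finite degree $d$. Its proper $(d+1)$-colourings form a strongly irreducible subshift, by greedy colouring. On this subshift, the $V_j$-invariant function $x\mapsto x(1)$ distinguishes $x$ from $\lambda x$ for every $\lambda\in V_ja$.

List these countably many subshifts as $M_1,M_2,\dots$. Every subflow of $M=\prod_iM_i$ is separated.

**Claim.** *Let $X$ be strongly irreducible, $U\subseteq X$ nonempty and clopen, and $N\in\mathcal N$. There is a strongly irreducible $Y\subseteq X$ in which every $N$-orbit meets $U$.*

Let $D$ witness strong irreducibility. Choose $x_*\in X$ and a finite $E\ni1$ such that $x|_E=x_*|_E$ implies $x\in U$ for $x\in X$. Choose $K=V_m$ preserving $U$. Cover $L=E^{-1}DE$ by cosets $d_1K,\dots,d_rK$. Let $C\subseteq N$ consist of $r+1$ elements that are distinct modulo $\Gamma_1$, and put

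$$F=\bigcup_id_i^{-1}CC^{-1}d_i\subseteq N,\qquad B=L\cup FK.$$

The set $B$ is compact and symmetric, since $K$ commutes with $F$. Call $S\subseteq\Lambda$ *spaced* if $s's^{-1}\notin B$ for distinct $s,s'\in S$. A maximal spaced set satisfies $BS=\Lambda$.

Every maximal spaced set $S$ also satisfies

$$FC\cap KS\ne\emptyset.\tag{4}$$

Otherwise $C\subseteq LS$. By pigeonhole, there are distinct $c,c'\in C$ with $c=d_iks$ and $c'=d_ik's'$, where $k,k'\in K$ and $s,s'\in S$. Then

$$s's^{-1}=k'^{-1}(d_i^{-1}c'c^{-1}d_i)k\in FK,$$

so $s=s'$. Hence $d_i^{-1}c'c^{-1}d_i\in K\cap\Gamma\subseteq\Gamma_1$. Since $\Gamma_1$ is central, this contradicts the choice of $C$.

Let $Y_0$ consist of those $x\in X$ for which some maximal spaced set $S$ satisfies $(sx)|_E=x_*|_E$ for all $s\in S$. This set is invariant. It is nonempty because the sets $Es$ are pairwise $D$-apart. By (4), it lies in the closed set $(FC)^{-1}U$. So every $N$-orbit in $Y=\overline{Y_0}$ meets $U$.

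To check strong irreducibility, take $x_0,x_1\in Y_0$ with witnesses $S_0,S_1$, and let $T_0,T_1$ be $B^5$-apart. The set

$$(S_0\cap B^2T_0)\cup(S_1\cap B^2T_1)$$

is spaced. Extend it to a maximal spaced set $S$. Since $BT_i\subseteq B(S_i\cap B^2T_i)$, we have $S\cap BT_i\subseteq S_i$.

The two sets $T_i\cup E(S\cap BT_i)$, together with the sets $Es$ for the remaining $s\in S$, are pairwise $D$-apart. Glue $x_0,x_1$ on the first two sets and $s^{-1}x_*$ on each remaining $Es$. The result lies in $Y_0$ and agrees with $x_i$ on $T_i$. By compactness, this gluing property passes to $Y$. The claim follows.

Now enumerate the pairs $(U,N)$ with $U\subseteq M$ clopen and $N\in\mathcal N$. Construct decreasing subflows of the form $X_n\times\prod_{i>k_n}M_i$, with $X_n$ strongly irreducible. At each step, increase $k_n$ until the current $U$ depends only on the first $k_n$ factors. If $U$ meets the current subflow, apply the claim.

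Let $W$ be the intersection. Every clopen set meeting $W$ meets every $N$-orbit in $W$, as required. ∎

*Proof of Theorem A.* Assume (1). Subgroups of $\mathrm{Homeo}(X)$ are totally disconnected and second countable. The group $Z(G)$ acts faithfully and is central in $\mathrm{Aut}(X,G)$. If it were both relatively compact and of finite index in $G$, then $G$ would be relatively compact, and so equicontinuous. This proves (2).

Assume (2). Give $G$ the discrete topology and form the central product

$$\Lambda=(G\times H)/\{(z,\iota(z)^{-1}):z\in Z(G)\}.$$

The subgroup factored out is discrete and central, so $\Lambda$ is a locally compact Polish group. It contains commuting copies of $G$ and $H$, with $H$ open, $\Lambda=GH$, $G\cap H=Z(G)$ and $C_\Lambda(G)=H$.

By van Dantzig's theorem, $H$ has a decreasing neighbourhood basis of compact open subgroups $V_j$. With $\Gamma=G$, these form a frame. The last condition in (2) implies that $G$ is large.

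Let $\mathcal A$ consist of the inner automorphisms of $G$. Let $\mathcal N$ consist of $G$ and the normal cores in $G$ of those $G_{\alpha,j}$ that have finite index. These subgroups are large and normal in $\Lambda$.

Apply Proposition 3 and then Theorem 2. The resulting $G$-action on $X$ is free and minimal. Part (b), with $\alpha=\mathrm{id}$, gives

$$\mathrm{Aut}(X,G)=C_\Lambda(G)=H.$$

Finally, $G$ meets infinitely many cosets of $V_1$. So it is not relatively compact in the closed subgroup $\Lambda\le\mathrm{Homeo}(X)$, and the action is not equicontinuous. ∎

## 5. Proof of Theorem B

Enumerate the clopen subsets of $Y$, and let $V_j\le H$ be the subgroup preserving each of the first $j$ of them. We first note:

$(**)$ *If $h\in H\setminus V_j$ and $y\in Y$, some $V_j$-invariant clopen set separates $y$ from $hy$.*

Indeed, choose $U$ among the first $j$ sets with $h^{-1}U\ne U$. By minimality, $\delta y\in U\mathbin\triangle h^{-1}U$ for some $\delta\in\Delta$. The set $\delta^{-1}U$ works.

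*Proof of B(2).* Since $T$ is not equicontinuous, some clopen set has an infinite $T$-orbit. Start the enumeration with it. Then $\Lambda=H$, $\Gamma=\langle T\rangle$ and $(V_j)$ form a frame with $\Gamma_1=\{1\}$. By $(**)$, $Y$ is separated. Apply Theorem 2 with $\mathcal A=\{\mathrm{id}_\Gamma\}$. ∎

For B(1), use the frame with $\Lambda=G\times H$, $\Gamma=G$ and the same $V_j$. Define $\mathcal A$ and $\mathcal N$ as in the proof of Theorem A.

Proposition 3, applied to the discrete frame of $G$, gives a free $G$-flow $\Xi$ on which every $N\in\mathcal N$ is minimal. Fix $z_0\in\Xi$. The next construction is in the spirit of generic hyperfiniteness [SWW].

**Lemma 4.** *There is a map $b:G\to\Delta$ with the following properties.*

*(i) For each $f\in G$, there is a neighbourhood $O$ of $z_0$ such that $b(fg)=b(f)b(g)$ whenever $gz_0\in O$.*

*(ii) For each $N\in\mathcal N$, $\delta\in\Delta$ and neighbourhood $O$ of $z_0$, some $g\in N$ satisfies $gz_0\in O$ and $b(g)=\delta$.*

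*Proof.* List the pairs $(N_n,\delta_n)\in\mathcal N\times\Delta$, each infinitely often. We construct finite sets $F_n$ strictly increasing to $G$, clopen sets $O_n$ decreasing to $\{z_0\}$, and the values of $b$ on $F_n$. Start with $F_0=\{1\}$, $O_0=\Xi$ and $b(1)=1$.

An *$n$-column* is a set $F_nz$ with $z\in O_n$. We maintain the following conditions for all $m\le n$.

1. The sets $fO_n$, $f\in F_n$, are disjoint. Each is contained in $O_m$ or disjoint from it.
2. An $m$-column that meets an $n$-column is contained in it.
3. If $g\in F_n$ and $gz_0\in O_m$, then $b(fg)=b(f)b(g)$ for all $f\in F_m$.

Condition 3 makes sense because condition 2 and freeness give $F_mg\subseteq F_n$.

Suppose stage $n$ is complete. The maximal columns of levels at most $n$ partition $\Xi$, and every $n$-column is maximal. Choose $g_n\in N_n\setminus F_n$ with $g_nz_0\in O_n$. Choose a finite $F_{n+1}$ containing $F_n$, $g_n$ and the $n$th element of $G$, such that $F_{n+1}z_0$ is a union of maximal columns.

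On each of these columns $F_kg'z_0$, where $g'z_0\in O_k$, define

$$b(ug')=b(u)c_{g'}\qquad(u\in F_k).$$

Here $c_{g_n}=\delta_n$, and all other $c_{g'}$ equal $1$. This extends $b|_{F_n}$.

Choose a clopen neighbourhood $O_{n+1}\subseteq O_n$ of $z_0$, of diameter less than $2^{-n}$, with disjoint $F_{n+1}$-translates. Make it so small that, for $f\in F_n^{-1}F_{n+1}$ and $m\le n$, the set $fO_{n+1}$ is contained in $O_m$ or disjoint from it. This gives condition 1. It also shows that lower columns meet every $(n+1)$-column in the same pattern in which they meet $F_{n+1}z_0$, which gives condition 2.

For condition 3, the case $m=n+1$ forces $g=1$. If $m\le n$, the column $F_mgz_0$ lies in one of the maximal columns $F_kg'z_0$, with $k\ge m$. Write $g=ug'$ with $u\in F_k$. Condition 1 at stage $k$ gives $uz_0\in O_m$. Hence

$$b(fg)=b(fu)c_{g'}=b(f)b(u)c_{g'}=b(f)b(g).$$

This completes the induction. Condition 3 gives (i), and $b(g_n)=\delta_n$ gives (ii). ∎

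*Proof of B(1).* Let $G$ act on $\Xi\times Y^G$ diagonally, by the right shift on $Y^G$. Let $H$ act trivially on $\Xi$ and coordinatewise on $Y^G$, as in [CP]. Put

$$e(y)=\big(z_0,(b(f)y)_{f\in G}\big),\qquad W=\overline{G\,e(Y)}.$$

Since $he(y)=e(hy)$, this is a $\Lambda$-flow. It is separated. For $(g,h)$ with $g\ne1$, use freeness of $\Xi$. For $g=1$, apply $(**)$ to one coordinate.

By Lemma 4(i),

$$g_nz_0\to z_0,\quad b(g_n)y_n\to y\quad\Longrightarrow\quad g_ne(y_n)\to e(y).\tag{5}$$

By compactness of $Y$, the fibre of $W$ over $z_0$ is therefore exactly $e(Y)$.

Let $N\in\mathcal N$, and let $W'\subseteq W$ be nonempty, closed and $N$-invariant. It projects onto $\Xi$, so it contains some $e(y)$. By (5) and Lemma 4(ii), it contains $e(\Delta y)$, and hence $e(Y)$. Since $N$ is normal, the same argument applies to $gW'$ for every $g\in G$. Thus $W'\supseteq G\,e(Y)$, so $W'=W$.

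Every $N\in\mathcal N$ is therefore minimal on $W$. Theorem 2 gives a free minimal Cantor $G$-action with centralizer $C_\Lambda(G)=Z(G)\times H$. ∎

## 6. Proof of Theorem C

**(1)** We use the following theorem of Bernshteyn and Frisch [BF], which is needed nowhere else in this paper. For any countable family of infinite subgroups of a countable group $\Lambda$, there is a free subshift $W\subseteq\{0,1\}^\Lambda$ on which all of them act minimally.

Apply it to the infinite finitely generated subgroups. Use the discrete frame, and let $\mathcal A$ consist of all homomorphisms from these subgroups to $\Lambda$. This family is countable. Finite-index subgroups of its domains are again infinite and finitely generated, so Theorem 2 applies.

If $G\le\Lambda$ is not locally finite, it contains an infinite finitely generated subgroup $G_0$, and so acts minimally on $X$. If $\varphi G\varphi^{-1}\subseteq\Lambda$, then conjugation by $\varphi$ restricts on $G_0$ to a member of $\mathcal A$. Hence $\varphi\in\Lambda$.

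**(2)** Given a countable group $Q$, use the discrete frame of $\Lambda=\mathbb Z\times Q$. Let $T$ generate the first factor, and let $\mathcal A$ consist of the two automorphisms of $\langle T\rangle$. Proposition 3 and Theorem 2 give a Cantor action in which $T$ is minimal and $N_{\mathrm{Homeo}(X)}(\langle T\rangle)=\Lambda$.

By Giordano, Putnam and Skau [GPS, §§4–5], every minimal Cantor homeomorphism satisfies

$$\mathrm{Out}([[T]])\cong N_{\mathrm{Homeo}(X)}(\langle T\rangle)/\langle T\rangle.$$

Here this quotient is $Q$. ∎

## 7. Proof of Theorem D

**(1)** For $n\ge1$, let $Q_n=(\mathbb Z/4^n\mathbb Z)^2$ and

$$I_n=\{(v_1,v_2)\in\{0,\dots,4^n-1\}^2:v_1\equiv2^{n-1}\pmod{2^n}\}.$$

Then $|I_n|=8^n$. For any choice of subsets $S_n\subseteq I_n$, also regarded as subsets of $Q_n$, we define a group of permutations of $\bigsqcup_n(Q_n\times\mathbb F_2^2)$.

For $v\in\mathbb Z^2$, let $\tau_v$ translate the first coordinate by $v$. On the $n$th piece, put

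$$s(q,i,k)=(q,\,i+1_{\{0\}}(q),\,k),\qquad t(q,i,k)=(q,\,i,\,k+i\,1_{S_n}(q)).$$

Let $H=\langle\tau_{(1,0)},\tau_{(0,1)},s,t\rangle$. It is a subgroup of $\prod_n(D\wr Q_n)$, where $D$ is dihedral of order eight. So it is residually finite and solvable.

For $v\in I_n$, the commutator $w_v=[s,\tau_v^{-1}t\tau_v]$ is a word of length at most $9\cdot4^n$ in the generators. The 2-adic valuation of $v_1$ is $n-1$, so $w_v$ is trivial on every piece except possibly the $n$th. If $v\notin S_n$, then $w_v=1$. If $v\in S_n$, then $w_v$ is the nontrivial element $z_n$ that adds $1_{\{0\}}(q)$ to $k$ on the $n$th piece. Note that $z_n$ does not depend on $v$.

A *code* consists of a finite alphabet $A$, a radius $r$, and eight local rules $A^{2r+1}\to A$, one for each generator and each inverse. Up to renaming letters, there are countably many codes. By the Curtis–Hedlund–Lyndon theorem, every embedding of $H$ in the automorphism group of a subshift $X$ is described by a code.

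Given such an embedding, suppose $S_n\ne\emptyset$. Then $z_n\in H$ acts nontrivially and commutes with the shift, so some $x\in X$ satisfies $(z_nx)_0\ne x_0$. Therefore

$$S_n=\{v\in I_n:(w_vx)_0\ne x_0\}.$$

This set is determined by the code and the word $x[-9r4^n,9r4^n]$. So a given code is compatible with at most $1+|A|^{18r4^n+1}$ choices of $S_n$, whatever the other sets $S_m$ are. For large $n$, this number is less than $2^{8^n}$.

Assign to each code its own sufficiently large $n$, and choose $S_n$ incompatible with that code. The resulting group $H$ has no embedding.

**(2)** The argument is modelled on the entropy method for random walks [KV]. Let $X$ have topological entropy $h$ and $p(n)$ words of length $n$. Put

$$e_n=\log p(2n+1)-(2n+1)h=o(n).$$

The set $\mathcal M$ of measures of maximal entropy is nonempty, compact, convex and invariant under automorphisms. Under any measure in $\mathcal M$, the Shannon entropy of $x[-n,n]$ is at least $(2n+1)h$.

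By compactness, it suffices to find a member of $\mathcal M$ fixed by a given finite set $S$ of automorphisms containing the identity. Let $r\ge1$ bound the radii of their inverses.

Take a random point $x$ with law in $\mathcal M$. Take $s_1,\dots,s_m$ uniform in $S$, independent of each other and of $x$. Put $x^{(k)}=s_k\cdots s_mx$, $x^{(m+1)}=x$ and $n=2rm$. Conditionally on $s_1,\dots,s_m$, the law of $x^{(1)}$ belongs to $\mathcal M$. So the mutual information satisfies

$$I\big(s_1,\dots,s_m\,;\,x^{(1)}[-n,n]\big)\le e_n.$$

By the chain rule, some $k\le m$ satisfies

$$I\big(s_k\,;\,x^{(1)}[-n,n]\ \big|\ s_1,\dots,s_{k-1}\big)\le e_n/m.$$

The word $x^{(k)}[-rm,rm]$ is determined by $x^{(1)}[-n,n]$ and $s_1,\dots,s_{k-1}$. Also, $(s_k,x^{(k)})$ is independent of $s_1,\dots,s_{k-1}$. Data processing gives

$$I\big(s_k\,;\,(s_kx^{(k+1)})[-rm,rm]\big)\le e_{2rm}/m\longrightarrow0.$$

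Let $\nu_m\in\mathcal M$ be the law of $x^{(k+1)}$, which is independent of $s_k$. Let $\nu\in\mathcal M$ be a limit point of $(\nu_m)$.

Take $y$ with law $\nu$ and an independent uniform $s\in S$. For each fixed $\ell$, continuity of mutual information on finite alphabets gives $I(s;(sy)[-\ell,\ell])=0$. Hence the measures $s_*\nu$, $s\in S$, all coincide. Since $S$ contains the identity, they all equal $\nu$. ∎

## References

[ABT] N. Aubrun, S. Barbieri, S. Thomassé, *Realization of aperiodic subshifts and uniform densities in groups*, Groups Geom. Dyn. 13 (2019).

[BF] A. Bernshteyn, J. Frisch, *Flows with minimal subdynamics*, arXiv:2509.03139.

[BT] C. Bruce, T. Takeishi, *Every countable group is the outer automorphism group of a topological full group*, arXiv:2612.03189.

[CCKP] S. Coles, V. Cyr, B. Kra, R. Pavlov, *Stable covers of subshifts*, arXiv:2602.04097.

[CP] M. I. Cortez, S. Petite, *Realization of big centralizers of minimal aperiodic actions on the Cantor set*, arXiv:1807.04654.

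[DDMP] S. Donoso, F. Durand, A. Maass, S. Petite, *On automorphism groups of Toeplitz subshifts*, Discrete Analysis (2017).

[DGKKK] K. Deka, F. García-Ramos, K. Kasprzak, P. Kunde, D. Kwietniak, *The conjugacy and flip conjugacy problem for Cantor minimal systems*, arXiv:2609.14656.

[FK] G. Fuhrmann, D. Kwietniak, *On tameness of almost automorphic dynamical systems for general groups*, Bull. London Math. Soc. 52 (2020).

[FSZ] J. Frisch, B. Seward, A. Zucker, *Minimal subdynamics and minimal flows without characteristic measures*, arXiv:2203.04875.

[FT] J. Frisch, O. Tamuz, *Characteristic measures of symbolic dynamical systems*, Ergodic Theory Dynam. Systems 42 (2022).

[GP] J. Gómez, S. Petite, *On the centralizer and normalizer groups of odometers and Toeplitz subshifts*, arXiv:2610.06488.

[GPS] T. Giordano, I. Putnam, C. Skau, *Full groups of Cantor minimal systems*, Israel J. Math. 111 (1999).

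[GTWZ] E. Glasner, T. Tsankov, B. Weiss, A. Zucker, *Bernoulli disjointness*, arXiv:1901.03406.

[HLY] W. Huang, H. Li, X. Ye, *Family-independence for topological and measurable dynamics*, arXiv:0908.0574.

[JM] K. Juschenko, N. Monod, *Cantor systems, piecewise translations and simple amenable groups*, Ann. of Math. 178 (2013).

[KV] V. Kaimanovich, A. Vershik, *Random walks on discrete groups: boundary and entropy*, Ann. Probab. 11 (1983).

[SWW] D. Sullivan, B. Weiss, J. D. M. Wright, *Generic dynamics and monotone complete C\*-algebras*, Trans. Amer. Math. Soc. 295 (1986).

[Z] A. Zucker, *Minimal flows with arbitrary centralizer*, arXiv:1909.08394.
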